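\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}[thm]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{pbmintro}[thmintro]{Problem}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Amenable actions on C$^*$-algebras and the Baum--Connes conjecture}
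\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Baum--Connes conjecture, in its strong form, with coefficients in any amenable action of a second countable, locally compact group on a separable, unital C$^*$-algebra. Unitality is not needed if the group is exact or, more generally, embeds coarsely into Hilbert space. This extends Tu's theorem from amenable actions on spaces to amenable actions on noncommutative algebras. The main step, valid for all groups, is a fixed point theorem: with amenable coefficients, every compact convex $G$-space is $KK^G$-equivalent to a point. As applications, we remove the Haagerup property from known results on the UCT for crossed products and on the uniqueness of amenable actions on Kirchberg algebras.
\end{abstract}

\maketitle

\section{Introduction}

Amenability of an action of a group $G$ on a C$^*$-algebra $A$, introduced in \cite{AD} and extended to locally compact groups in \cite{BEW}, is meant to make the action behave as if $G$ were amenable. In many respects it does. The full and reduced crossed products agree, nuclearity passes to them, and there are approximately central substitutes for F{\o}lner sets \cite{OS}. On Kirchberg algebras, amenable outer actions are classified by equivariant $KK$-theory \cite{GS}.

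This paper concerns the corresponding question in $K$-theory. Higson and Kasparov proved the Baum--Connes conjecture with arbitrary coefficients for groups with the Haagerup property, and in particular for amenable groups \cite{HK}. Tu extended their theorem to groupoids \cite{Tu}. His result covers amenable actions on spaces, and hence all \emph{strongly} amenable actions, for which amenability is witnessed in the center of the multiplier algebra. An action of a nonamenable group on a simple C$^*$-algebra is never strongly amenable, although there are many amenable ones (\cite{Suz19,OS,Suz26}). To our knowledge, it has remained open whether the Baum--Connes conjecture holds for amenable actions in general. Results which need it have instead assumed that $G$ has the Haagerup property; see \cite[Corollary~3.16]{GGKNV} and \cite[Section~6]{GS}.

Following \cite{MN}, write $\CI$ for the localizing subcategory of $KK^G$ generated by the algebras induced from compact subgroups. One says that $A$ satisfies the \emph{strong Baum--Connes conjecture} if it belongs to $\CI$.

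\begin{thmintro}[Theorem~\ref{thm:BC}]\label{intro:BC}
Let $\alpha\colon G\to\Aut(A)$ be an amenable action of a second countable, locally compact group on a separable C$^*$-algebra. Assume that $A$ is unital, or that $G$ embeds coarsely into Hilbert space (for example, that $G$ is exact). Then $A$ belongs to $\CI$. In particular, the assembly map
\[K_*^{\mathrm{top}}(G;A)\to K_*(A\rtimes_r G)\]
is an isomorphism.
\end{thmintro}

The theorem applies to all countable linear groups and all hyperbolic groups. These include infinite groups with property (T), for which the strong conjecture already fails for $A=\C$. For exact groups there is also a converse: the objects of $\CI$ are precisely those which are $KK^G$-equivalent to an amenable action (Corollary~\ref{cor:range}).

Our starting point is the work of Gardella, Geffen, Kranz, Naryshkin and Vaccaro \cite{GGKNV}. They show that tracial amenability of an action is equivalent to topological amenability on a compact convex space, namely the trace simplex. Along the way, they pair approximately invariant vectors in $\ell^2(G,A)$ with the orbit of a state, and obtain equivariant completely positive maps into a central sequence algebra; see \cite[Theorem~2.5]{GGKNV}. They also observe that the state space of $A$ cannot play this role for amenability in norm. We show that convex spaces do carry the $K$-theoretic content of amenability, provided that one keeps track of centrality. In Section~\ref{sec:convex}, we apply the same pairing to a long product of increasingly central vectors. A law of large numbers then makes the resulting maps asymptotically multiplicative. This leads to the following analogue of Day's fixed point theorem, with no restriction on the group.

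\begin{thmintro}[Theorem~\ref{thm:KK}]\label{intro:KK}
Let $\alpha\colon G\to\Aut(A)$ be an amenable action of a second countable, locally compact group on a separable C$^*$-algebra. Let $G$ act continuously and affinely on a nonempty, compact, metrizable convex set $Y$. Then the inclusion $A\to A\otimes C(Y)$ is a $KK^G$-equivalence.
\end{thmintro}

The idea of tensoring with functions on a convex space is due to Higson \cite{Hig}; see also \cite{STY,CEO}. He used that the inclusion above is an isomorphism on the topological side of the assembly map, and deduced injectivity of that map from Tu's theorem. Theorem~\ref{intro:KK} gives an isomorphism on the analytic side as well, and Theorem~\ref{intro:BC} follows by choosing $Y$ suitably. The fact that averages of commuting copies become classical is familiar from mean field theory \cite{RW}. Averages of this kind appear in the recent proof of equivariant $\mathcal Z$-stability for amenable groups \cite{OAI}. In extending that result to amenable actions, Gardella \cite{Gar} passes to an auxiliary action whose amenability weights are central, a step related in spirit to ours.

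Section~\ref{sec:BC} contains the proofs of these two theorems and their applications. The first application was previously available under the Haagerup property.

\begin{thmintro}[Corollary~\ref{cor:UCT}]
Let $G$ be a countable, torsion-free group acting amenably on a separable, unital C$^*$-algebra $A$. If $A$ satisfies the Universal Coefficient Theorem (UCT), then so does $A\rtimes_r G$.
\end{thmintro}

The second one combines Theorem~\ref{intro:BC} with the classification theorem of Gabe and Szab\'o. They proved part (1) below for groups with the Haagerup property. For amenable groups, part (2) is the classification statement in a conjecture of Izumi \cite{Izu}, established in \cite{Mey,GS}.

\begin{thmintro}[Corollaries~\ref{cor:ssa} and~\ref{cor:Izumi}]
Let $G$ be a countable, torsion-free group.
\begin{enumerate}
\item Any two amenable, outer actions of $G$ on a strongly self-absorbing Kirchberg algebra, such as $\mathcal O_2$ or $\mathcal O_\infty$, are cocycle conjugate.
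\item If $G$ embeds coarsely into Hilbert space, then two amenable, outer actions of $G$ on stable Kirchberg algebras are cocycle conjugate if and only if the associated bundles over $BG$ are isomorphic.
\end{enumerate}
\end{thmintro}

There is one case that we do not settle. Theorem~\ref{intro:KK} holds in it, but we know of no convex space to which Tu's theorem could be applied.

\begin{pbmintro}
Does Theorem~\ref{intro:BC} hold when $A$ is nonunital and $G$ does not embed coarsely into Hilbert space?
\end{pbmintro}

\section{Amenable actions and asymptotic fixed points}\label{sec:convex}

In this section we define fixed points of an affine action with coefficients in a C$^*$-algebra (Definition~\ref{df:fixed}), and show that they always exist when the coefficients are amenable (Theorem~\ref{thm:fixed}).

Throughout, $G$ is a second countable, locally compact group with a left Haar measure. A \emph{$G$-algebra} is a separable C$^*$-algebra $A$ with a point-norm continuous action $\alpha$ of $G$. Tensor products of C$^*$-algebras are minimal and carry the diagonal action.

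A \emph{$G$-correspondence over $A$} is a countably generated Hilbert $A$-module $\cH$, with a left action of $A$ by adjointable operators and a continuous linear action of $G$, such that
\[g(a\xi b)=\alpha_g(a)(g\xi)\alpha_g(b)\quad\mbox{and}\quad \ip{g\xi}{g\eta}=\alpha_g(\ip{\xi}{\eta})\]
for all $g\in G$, all $a,b\in A$ and all $\xi,\eta\in\cH$. Our main example is $\cH_n=L^2(G^n,A)$, the completion of $C_c(G^n,A)$ for the inner product $\ip{\xi}{\eta}=\int\xi(h)^*\eta(h)\,dh$. Here $A$ acts pointwise on both sides, and
\[(g\xi)(h_1,\dots,h_n)=\alpha_g\big(\xi(g^{-1}h_1,\dots,g^{-1}h_n)\big).\]
For $\xi\in C_c(G^n,A)$ and $\eta\in C_c(G^m,A)$, define $\xi\otimes\eta\in\cH_{n+m}$ by $(\xi\otimes\eta)(h,h')=\xi(h)\eta(h')$. Then
\begin{equation}\label{eq:tensor}
\begin{gathered}
\ip{\xi\otimes\eta}{\xi'\otimes\eta'}=\ip{\eta}{\ip{\xi}{\xi'}\eta'},\qquad \|\xi\otimes\eta\|\leq\|\xi\|\|\eta\|,\\
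\xi a\otimes\eta=\xi\otimes a\eta,\qquad g(\xi\otimes\eta)=g\xi\otimes g\eta.
\end{gathered}
\end{equation}

We only use amenability through its equivalence with the quasicentral approximation property.

\begin{thm}[{\cite[Theorem~3.2]{OS}}]\label{thm:QAP}
An action $\alpha\colon G\to\Aut(A)$ is amenable if and only if, for every finite set $S\subseteq A$, every compact set $K\subseteq G$ and every $\ep>0$, there is $\xi\in C_c(G,A)\subseteq\cH_1$ with $\|\xi\|\leq1$ such that
\[\|a\ip{\xi}{\xi}-a\|<\ep,\qquad \|a\xi-\xi a\|<\ep,\qquad \|g\xi-\xi\|<\ep\]
for all $a\in S$ and all $g\in K$.
\end{thm}

A \emph{convex $G$-space} is a nonempty, compact, metrizable, convex subset $Y$ of a locally convex space, with a continuous action of $G$ by affine maps. We write $\Aff(Y)$ for the continuous affine functions $Y\to\mathbb R$. They separate points, so they generate $C(Y)$ as a C$^*$-algebra. The action on $C(Y)$ is $(g\cdot f)(y)=f(g^{-1}y)$.

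\begin{df}\label{df:fixed}
Let $A$ be a $G$-algebra. A \emph{central path} is a pair $(\cH,\eta)$, consisting of a $G$-correspondence $\cH$ over $A$ and a norm continuous path $(\eta_t)_{t\geq1}$ in its unit ball, such that, as $t\to\infty$,
\begin{enumerate}
\item\label{it:unit} $\|a\ip{\eta_t}{\eta_t}-a\|\to0$, for all $a\in A$;
\item\label{it:central} $\|a\eta_t-\eta_ta\|\to0$, for all $a\in A$;
\item\label{it:inv} $\|g\eta_t-\eta_t\|\to0$, uniformly for $g$ in compact subsets of $G$.
\end{enumerate}
Let $Y$ be a convex $G$-space. An \emph{asymptotic fixed point of $Y$ with coefficients in $A$} is a central path $(\cH,\eta)$, together with a unital representation of $C(Y)$ on $\cH$ by adjointable operators. We require that this representation commutes with the left action of $A$, that $g(f\xi)=(g\cdot f)(g\xi)$ for all $g\in G$, $f\in C(Y)$ and $\xi\in\cH$, and that
\begin{enumerate}[resume]
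\item\label{it:eigen} $\big\|\big(f\eta_t-\eta_t\ip{\eta_t}{f\eta_t}\big)a\big\|\to0$, for all $f\in\Aff(Y)$ and all $a\in A$.
\end{enumerate}
\end{df}

Condition \eqref{it:eigen} says that $\eta_t$ is asymptotically an eigenvector for $C(Y)$, with eigenvalues in $A$. For $A=\C$, a genuine fixed point $y\in Y$ gives an example, by letting $C(Y)$ act on $\cH=\C$ through evaluation at $y$.

\begin{thm}\label{thm:fixed}
Let $\alpha\colon G\to\Aut(A)$ be an amenable action on a separable C$^*$-algebra. Then every convex $G$-space $Y$ has an asymptotic fixed point with coefficients in $A$.
\end{thm}

\begin{proof}
Fix $y_0\in Y$. Since the action on $Y$ is affine, the continuous map
\[b_n\colon G^n\to Y,\qquad b_n(h_1,\dots,h_n)=\tfrac1n(h_1y_0+\dots+h_ny_0),\]
is equivariant. Let $f\in C(Y)$ act on $\cH_n$ as multiplication by $f\circ b_n$, and set $\cH=\bigoplus_{n\geq1}\cH_n$. This representation of $C(Y)$ is unital and covariant, and it commutes with the left action of $A$. It remains to construct the path.

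Choose a dense sequence $(a_i)_{i\geq1}$ in the set of self-adjoint contractions of $A$, and a dense sequence $(f_i)_{i\geq 1}$ in the unit ball of $\Aff(Y)$. Choose compact sets $K_1\subseteq K_2\subseteq\dots$ whose interiors cover $G$. We construct $\xi_k\in C_c(G,A)$ with $\|\xi_k\|\leq1$ by induction on $k$, and write
\[\Phi_k(f)=\ip{\xi_k}{f\xi_k}=\int_G f(hy_0)\,\xi_k(h)^*\xi_k(h)\,dh\]
for $f\in C(Y)$. Suppose that $\xi_j$ has been chosen for $j<k$. Let $S_k$ be the set of all products of one, two or three elements of
\[\{a_i\colon i\leq k\}\cup\{\Phi_j(f_i)\colon j<k,\ i\leq k\}.\]
This is a finite set of contractions, closed under adjoints. Use Theorem~\ref{thm:QAP} to find $\xi_k$ such that, for all $x\in S_k$ and all $g\in K_k$,
\begin{enumerate}[label=(a.\arabic*)]
\item\label{a1} $\|x\Phi_k(1)-x\|\leq2^{-k}$;
\item\label{a2} $\|x\xi_k-\xi_kx\|\leq2^{-k}$;
\item\label{a3} $\|g\xi_k-\xi_k\|\leq2^{-k}$.
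\end{enumerate}
For $x\in S_k$ and $\xi\in\cH_1$, we have $x\ip{\xi_k}{\xi}=\ip{\xi_kx^*}{\xi}$ and $\ip{\xi_k}{x\xi}=\ip{x^*\xi_k}{\xi}$. Thus \ref{a2} gives
\begin{equation}\label{eq:move}
\|x\ip{\xi_k}{\xi}-\ip{\xi_k}{x\xi}\|\leq2^{-k}\|\xi\|.
\end{equation}

For $n\geq1$, set
\[\zeta_n=\xi_{n+1}\otimes\xi_{n+2}\otimes\dots\otimes\xi_{2n}\in\cH_n.\]
By \eqref{eq:tensor}, we have $\|\zeta_n\|\leq1$. Treating one tensor factor at a time, we obtain from \ref{a2} and \ref{a3} that
\begin{equation}\label{eq:zeta}
\|a_i\zeta_n-\zeta_na_i\|\leq2^{-n}\quad\mbox{and}\quad\|g\zeta_n-\zeta_n\|\leq2^{-n}
\end{equation}
for all $i\leq n$ and all $g\in K_n$.

In the next two claims, fix $n\geq1$, an element $a\in\{a_1,\dots,a_n\}$, and a function $f\in\{f_1,\dots,f_n\}$. Label the coordinates of $G^n$ as $h_{n+1},\dots,h_{2n}$. For $I\subseteq\{n+1,\dots,2n\}$, let $T_I$ be the operator on $\cH_n$ of multiplication by $\prod_{k\in I}f(h_ky_0)$. The first claim says that distinct coordinates are almost independent.

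\begin{clm}\label{clm:indep}
If $|I|\leq2$, then
\[\Big\|a\ip{\zeta_n}{T_I\zeta_n}-a\prod_{k\in I}\Phi_k(f)\Big\|\leq3\cdot2^{-n},\]
where the product is taken in increasing order and the empty product is $1$.
\end{clm}

Set $u_k=f$ if $k\in I$, and $u_k=1$ otherwise. Put $w_n=1$, in the unitization of $A$, and $x_n=a$. For $n<k\leq2n$, define
\[w_k=\ip{\xi_k}{u_kw_{k-1}\xi_k}\quad\mbox{and}\quad
x_k=\begin{cases}x_{k-1}\Phi_k(f),& k\in I,\\ x_{k-1},& k\notin I.\end{cases}\]
Each $w_k$ is a contraction, and $w_{2n}=\ip{\zeta_n}{T_I\zeta_n}$ by \eqref{eq:tensor}. Both $a$ and $x_{k-1}$ belong to $S_k$, so \eqref{eq:move} yields
\begin{align*}
\|aw_k-\ip{\xi_k}{u_kaw_{k-1}\xi_k}\|&\leq2^{-k},\\
\|x_{k-1}\Phi_k(u_k)-\ip{\xi_k}{u_kx_{k-1}\xi_k}\|&\leq2^{-k}.
\end{align*}
The two inner products differ by at most $\|aw_{k-1}-x_{k-1}\|$. Moreover, $x_{k-1}\Phi_k(u_k)$ equals $x_k$ if $k\in I$, and is within $2^{-k}$ of $x_k$ otherwise, by \ref{a1}. Hence
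\[\|aw_k-x_k\|\leq\|aw_{k-1}-x_{k-1}\|+3\cdot2^{-k}.\]
Since $aw_n=x_n$, summing over $k$ proves Claim~\ref{clm:indep}.

Consider the self-adjoint contraction
\[m_n(f)=\frac1n\sum_{k=n+1}^{2n}\Phi_k(f)\in A.\]

\begin{clm}\label{clm:moments}
For $p=0,1,2$, we have
\[\big\|a\ip{\zeta_n}{f^p\zeta_n}-a\,m_n(f)^p\big\|\leq\tfrac2n+5\cdot2^{-n}.\]
\end{clm}

For $p=0$, apply Claim~\ref{clm:indep} with $I=\emptyset$. Because $f$ is affine, it acts on $\cH_n$ as $\frac1n\sum_kT_{\{k\}}$, and so the case $p=1$ also follows from Claim~\ref{clm:indep}. For $p=2$, write
\[a\ip{\zeta_n}{f^2\zeta_n}-a\,m_n(f)^2=\frac1{n^2}\sum_{j,k=n+1}^{2n}a\Big(\ip{\zeta_n}{T_{\{j\}}T_{\{k\}}\zeta_n}-\Phi_j(f)\Phi_k(f)\Big).\]
The $n$ summands with $j=k$ have norm at most $2$. If $j<k$, then $\Phi_j(f)\in S_k$. By \eqref{eq:move}, the product $\Phi_j(f)\Phi_k(f)$ is then within $2^{-k}$ of the self-adjoint element $\ip{\xi_k}{f\Phi_j(f)\xi_k}$. Therefore $\|[\Phi_j(f),\Phi_k(f)]\|\leq2\cdot2^{-n}$. Together with Claim~\ref{clm:indep}, this shows that every summand with $j\neq k$ has norm at most $5\cdot2^{-n}$. This proves Claim~\ref{clm:moments}.

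\medskip

We now join the vectors $\zeta_n$. For $t=n+s$, with $n\geq1$ and $s\in[0,1]$, set
\[\eta_t=\sqrt{1-s}\,\zeta_n+\sqrt s\,\zeta_{n+1}\in\cH_n\oplus\cH_{n+1}\subseteq\cH.\]
This is a continuous path, and for every $u\in C(Y)$ we have
\begin{equation}\label{eq:interp}
\ip{\eta_t}{u\eta_t}=(1-s)\ip{\zeta_n}{u\zeta_n}+s\ip{\zeta_{n+1}}{u\zeta_{n+1}}.
\end{equation}
In particular, $\|\eta_t\|\leq1$. By linearity and density, it suffices to check the conditions of Definition~\ref{df:fixed} for $a=a_i$ and $f=f_j$. Conditions \eqref{it:central} and \eqref{it:inv} follow from \eqref{eq:zeta}.

The averages $m_n(f)$ and $m_{n+1}(f)$ have $n-1$ terms in common, whence $\|m_{n+1}(f)-m_n(f)\|\leq4/(n+1)$. Combining this with Claim~\ref{clm:moments} and \eqref{eq:interp}, we get
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\big\|a\ip{\eta_t}{f^p\eta_t}-a\,m_{\lfloor t\rfloor}(f)^p\big\|=0\qquad(p=0,1,2).
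\end{equation}
For $p=0$, this is condition \eqref{it:unit}. Finally, set $c_t=\ip{\eta_t}{f\eta_t}=c_t^*$. Using $\ip{\eta_t}{\eta_t}\leq1$, we find
\begin{align*}
\ip{(f\eta_t-\eta_tc_t)a}{(f\eta_t-\eta_tc_t)a}
&=a\big(\ip{\eta_t}{f^2\eta_t}-2c_t^2+c_t\ip{\eta_t}{\eta_t}c_t\big)a\\
&\leq a\ip{\eta_t}{f^2\eta_t}a-(ac_t)(ac_t)^*.
\end{align*}
By \eqref{eq:limit}, both terms in the last line are asymptotic in norm to $a\,m_{\lfloor t\rfloor}(f)^2a$. This proves condition \eqref{it:eigen}.
\end{proof}

\begin{rem}
The maps $\Phi_k$ are norm versions of those in the proof of (1)$\Rightarrow$(3) in \cite[Theorem~2.5]{GGKNV}. They make sense for any compact $G$-space, but they are only completely positive. Convexity of $Y$ is what allows us to define $b_n$, and thereby to make the variance in \eqref{it:eigen} tend to zero.
\end{rem}

\subsection{Examples}
We will apply Theorem~\ref{thm:fixed} to two convex spaces, both of which are known.

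\begin{eg}[\cite{Hig,CEO}]\label{eg:Prob}
If $G$ is exact, then it acts amenably on a compact, metrizable space $X$; see \cite{BCL}. The space $\Prob(X)$ of probability measures on $X$ is a convex $G$-space. The action on it is again amenable, since approximately equivariant maps $X\to\Prob(G)$ extend to $\Prob(X)$ by integration.
\end{eg}

A kernel $k\colon G\times G\to\mathbb R$ is of \emph{negative type} if it is symmetric, vanishes on the diagonal, and satisfies $\sum_{i,j}\lambda_i\lambda_jk(g_i,g_j)\leq0$ whenever $\lambda_i\in\mathbb R$ and $\sum_i\lambda_i=0$. In this case, $\sqrt k$ is a pseudometric. For a compact $G$-space $Y$, the groupoid $G\ltimes Y$ has the \emph{Haagerup property} if there is a continuous, proper function $\psi\colon G\times Y\to[0,\infty)$ such that $(g,h)\mapsto\psi(hg^{-1},gy)$ is of negative type for every $y\in Y$.

A map $F$ from $G$ to a Hilbert space is a \emph{coarse embedding} if, for every set $E\subseteq G\times G$, the function $\|F(g)-F(h)\|$ is bounded on $E$ precisely when $\{g^{-1}h\colon(g,h)\in E\}$ is relatively compact. Exact groups admit coarse embeddings; see \cite{BCL,DL}. The next lemma is a form of a construction in \cite{STY,DL}. We include a proof since we need the space to be convex.

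\begin{lma}\label{lma:kernels}
If $G$ embeds coarsely into Hilbert space, then there is a convex $G$-space $Y$ such that $G\ltimes Y$ has the Haagerup property.
\end{lma}

\begin{proof}
Let $F$ be a coarse embedding. Partition $G$ into countably many Borel sets, each contained in a left translate of one fixed compact set. After a bounded perturbation, we may assume that $F$ is constant on each of them. Fix a positive function $\varphi\in C_c(G)$ of integral $1$, and set $\widetilde F(g)=\int F(gs)\varphi(s)\,ds$. This is another bounded perturbation of $F$, and
\[\widetilde F(gt)-\widetilde F(g)=\int_G\big(F(gs)-F(g)\big)\big(\varphi(t^{-1}s)-\varphi(s)\big)\,ds.\]
Let $\rho_-(t)$ and $\rho_+(t)$ be the infimum and the supremum of $\|\widetilde F(gt)-\widetilde F(g)\|^2$ over $g\in G$. Then $\rho_-$ tends to infinity at infinity, and $\rho_+$ is locally bounded. The last formula shows that $\rho_+(t)\to0$ as $t\to e$.

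Let $Y$ be the set of kernels $k$ of negative type with
\[\rho_-(g^{-1}h)\leq k(g,h)\leq\rho_+(g^{-1}h)\]
for all $g,h\in G$. It is convex, and contains the kernel $\|\widetilde F(g)-\widetilde F(h)\|^2$. The triangle inequality for $\sqrt k$ shows that $Y$ is equicontinuous. By the Arzel\`a--Ascoli theorem, it is compact and metrizable for the topology of locally uniform convergence. The formula $(tk)(g,h)=k(t^{-1}g,t^{-1}h)$ defines a continuous affine action on $Y$.

Set $\psi(g,k)=k(e,g^{-1})$. This function is continuous, and it is proper because $\psi(g,k)\geq\rho_-(g^{-1})$. Finally, $\psi(hg^{-1},gk)=k(g^{-1},h^{-1})$ is of negative type as a function of $(g,h)$.
\end{proof}

\section{The Baum--Connes conjecture for amenable actions}\label{sec:BC}

The proof of Theorem~\ref{intro:BC} has two steps. In Proposition~\ref{prop:KK}, we use an asymptotic fixed point to invert the inclusion $A\to A\otimes C(Y)$ in $KK^G$. In Theorem~\ref{thm:BC}, we apply this to the space from Lemma~\ref{lma:kernels}. The section ends with the applications to classification.

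\subsection{From asymptotic fixed points to $KK^G$-equivalences}
We refer to \cite{Kas} for equivariant $KK$-theory, and write Kasparov products as compositions. Let $B$ and $D$ be $G$-algebras. An element of $KK_1^G(B,D)$ is given by a countably generated Hilbert $G$-$D$-module, a covariant representation $\pi$ of $B$ on it, and a self-adjoint operator $F$. One requires that $g\mapsto g(F)$ is norm continuous, and that
\[[F,\pi(b)],\qquad (F^2-1)\pi(b),\qquad (g(F)-F)\pi(b)\]
are compact for all $b\in B$ and all $g\in G$. For vectors $\xi,\eta$ in a Hilbert module, we write $\theta_{\xi,\eta}$ for the operator $\zeta\mapsto\xi\ip{\eta}{\zeta}$. We abbreviate $J=C_0((0,\infty))$, with the trivial action.

\begin{prop}\label{prop:KK}
Let $A$ be a $G$-algebra, and let $Y$ be a convex $G$-space which has an asymptotic fixed point with coefficients in $A$. Then the inclusion $\iota\colon A\to A\otimes C(Y)$, given by $\iota(a)=a\otimes1$, is a $KK^G$-equivalence.
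\end{prop}

\begin{proof}
Given a central path $(\cH,\eta)$, extend it by setting $\eta_t=t\eta_1$ for $t\in(0,1]$, and put
\[P_t=\theta_{\eta_t,\eta_t},\qquad F_t=2P_t-1.\]
We regard $P$ and $F$ as operators on the Hilbert $A\otimes J$-module $\mathcal E=C_0((0,\infty),\cH)$. The compact operators on $\mathcal E$ are the elements of $C_0((0,\infty),\mathcal K(\cH))$.

\begin{clm}\label{clm:cycle}
Every central path defines a class $[\cH,\eta]\in KK_1^G(A,A\otimes J)$ by means of $(\mathcal E,F)$. For an asymptotic fixed point, $(\mathcal E,F)$ also defines a class $z\in KK_1^G(A\otimes C(Y),A\otimes J)$, and $z\circ[\iota]=[\cH,\eta]$.
\end{clm}

We treat the case of an asymptotic fixed point; for a central path, take $f=1$ below, in which case condition \eqref{it:eigen} follows from \eqref{it:unit}. Let $\pi$ be the covariant representation of $A\otimes C(Y)$ given by $\pi(a\otimes f)\xi=af\xi$. The path $P_t$ is norm continuous, consists of compact operators, and tends to $0$ as $t\to0$. Thus we only need to show that the relevant operators tend to $0$ as $t\to\infty$. We write $\approx$ when a difference tends to $0$ in norm.

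Fix $a\in A$ and $f\in\Aff(Y)$, and set $c_t=\ip{\eta_t}{f\eta_t}$. By \eqref{it:central} and \eqref{it:eigen}, we have $af\eta_t\approx f\eta_ta\approx\eta_tc_ta$, and likewise with $a^*$ in place of $a$. Condition \eqref{it:central} also gives $c_ta\approx ac_t$. Hence
\[\pi(a\otimes f)P_t\approx\theta_{\eta_tc_ta,\,\eta_t}\approx\theta_{\eta_tac_t,\,\eta_t}=\theta_{\eta_t,\,\eta_tc_ta^*}\approx P_t\,\pi(a\otimes f).\]
The elements $a\otimes f$ generate $A\otimes C(Y)$, so $[F,\pi(b)]$ is compact for all $b$. Next, set $e_t=\ip{\eta_t}{\eta_t}$. By \eqref{it:central} and \eqref{it:unit}, we have
\[(P_t^2-P_t)\pi(a\otimes1)=\theta_{\eta_t(e_t-1),\,a^*\eta_t}\approx\theta_{\eta_t(e_t-1)a,\,\eta_t}\approx0.\]
Since $F^2-1=4(P^2-P)$, and since $A\otimes1$ contains an approximate unit for $A\otimes C(Y)$, the operator $(F^2-1)\pi(b)$ is compact for all $b$. Finally, $g(P_t)=\theta_{g\eta_t,g\eta_t}$. By \eqref{it:inv}, the difference $g(P_t)-P_t$ tends to $0$ uniformly for $g$ in compact sets. It is jointly continuous in $(g,t)$ and tends to $0$ uniformly in $g$ as $t\to0$. Hence $g(F)-F$ is compact and depends continuously on $g$. This proves Claim~\ref{clm:cycle}.

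\begin{clm}\label{clm:Bott}
For every central path, the class $[\cH,\eta]$ is invertible.
\end{clm}

We first show that this class does not depend on the central path. Let $(\cH',\eta')$ be another one. For $s\in[0,\pi/2]$, the vectors
\[\cos(s)\,\eta_t\oplus\sin(s)\,\eta_t'\in\cH\oplus\cH'\]
form a central path. The associated operators depend norm continuously on $s$, so they form an operator homotopy. At $s=0$ we get $F\oplus(-1)$, and at $s=\pi/2$ we get $(-1)\oplus F'$. The summands with operator $-1$ are degenerate, whence $[\cH,\eta]=[\cH',\eta']$.

Now set $e_t=\ip{\eta_t}{\eta_t}$ for $t\geq1$. By \eqref{it:unit} and \eqref{it:inv}, this is an asymptotically invariant approximate unit of $A$. Hence $(A,e)$ is a central path. Its operator is $2e_t^2-1$ for $t\geq1$, and $2t^2e_1^2-1$ for $t\leq1$. After multiplication by any $a\in A$, it differs from the scalar function $\chi(t)=2\min\{t,1\}^2-1$ by an element of $A\otimes J$. Therefore $[A,e]=1_A\otimes\beta$, where $\beta\in KK_1(\C,J)$ is the class of $(J,\chi)$. Since $\chi$ runs from $-1$ to $1$, the class $\beta$ is the Bott generator, which is invertible. This proves Claim~\ref{clm:Bott}.

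\medskip

By the two claims, the element
\[x=[\cH,\eta]^{-1}\circ z\in KK^G(A\otimes C(Y),A)\]
satisfies $x\circ[\iota]=1_A$. To see that $x$ is also a right inverse, let $j_1,j_2\colon C(Y)\to C(Y)\otimes C(Y)$ be the two factor embeddings. They are equivariantly homotopic through the maps sending $f$ to the function $(y,y')\mapsto f((1-s)y+sy')$. Bifunctoriality of the exterior product gives
\begin{align*}
[\iota]\circ x&=(x\otimes1_{C(Y)})\circ[\id_A\otimes j_1]\\
&=(x\otimes1_{C(Y)})\circ[\id_A\otimes j_2]
=(x\circ[\iota])\otimes1_{C(Y)}=1_{A\otimes C(Y)}.\qedhere
\end{align*}
\end{proof}

Theorem~\ref{thm:fixed} and Proposition~\ref{prop:KK} together give the following.

\begin{thm}\label{thm:KK}
Let $\alpha\colon G\to\Aut(A)$ be an amenable action on a separable C$^*$-algebra, and let $Y$ be a convex $G$-space. Then $\iota\colon A\to A\otimes C(Y)$ is a $KK^G$-equivalence.
\end{thm}

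\subsection{Establishing the strong Baum--Connes conjecture}
Recall that $\CI$ is the smallest triangulated subcategory of $KK^G$ which is closed under countable direct sums and isomorphism, and contains $\mathrm{Ind}_H^GD$ for every compact subgroup $H$ and every $H$-algebra $D$. A morphism in $KK^G$ is a \emph{weak equivalence} if it is invertible in $KK^H$ for every compact subgroup $H$. We need the following results of Meyer and Nest.

\begin{thm}[{\cite[Section~4, Theorems~5.2, 7.1 and~9.3]{MN}}]\label{thm:MN}
Let $A$ and $B$ be $G$-algebras, and assume that $A$ belongs to $\CI$.
\begin{enumerate}
\item\label{mn:ideal} $A\otimes B$ belongs to $\CI$.
\item\label{mn:BC} The assembly map $K_*^{\mathrm{top}}(G;A)\to K_*(A\rtimes_rG)$ is an isomorphism.
\item\label{mn:weak} If $B$ belongs to $\CI$, then every weak equivalence in $KK^G(A,B)$ is invertible.
\item\label{mn:RKK} The inflation map $KK^G(A,B)\to RKK^G(\mathcal EG;A,B)$ is bijective, where $\mathcal EG$ is a locally compact, second countable, universal proper $G$-space.
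\item\label{mn:UCT} $A\rtimes_rG$ belongs to the localizing subcategory of $KK$ generated by the algebras $A\rtimes H$, for compact subgroups $H$ of $G$.
\end{enumerate}
\end{thm}

We also need Tu's theorem, in the formulation of \cite[Theorem~8.5]{MN}.

\begin{thm}[{\cite[Proposition~3.8, Th\'eor\`eme~9.3]{Tu}}]\label{thm:Tu}
Let $Y$ be a compact, metrizable $G$-space such that $G\ltimes Y$ has the Haagerup property. Then $C(Y)$ belongs to $\CI$. This applies in particular when $G\curvearrowright Y$ is amenable.
\end{thm}

We can now prove the main result.

\begin{thm}\label{thm:BC}
Let $\alpha\colon G\to\Aut(A)$ be an amenable action on a separable C$^*$-algebra. Assume that $A$ is unital, or that $G$ embeds coarsely into Hilbert space. Then $A$ belongs to $\CI$, and the assembly map for $G$ with coefficients in $A$ is an isomorphism.
\end{thm}

\begin{proof}
We may assume that $A\neq0$. If $A$ is unital, then $G$ acts amenably on the compact space $S(A)$ by \cite[Proposition~3.5]{OS}, so $G$ is exact. In either case, then, $G$ embeds coarsely into Hilbert space. Let $Y$ be as in Lemma~\ref{lma:kernels}. By Theorem~\ref{thm:Tu} and part~\eqref{mn:ideal} of Theorem~\ref{thm:MN}, the algebra $A\otimes C(Y)$ belongs to $\CI$. By Theorem~\ref{thm:KK}, so does $A$. The last assertion is part~\eqref{mn:BC} of Theorem~\ref{thm:MN}.
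\end{proof}

For exact groups, this is the only restriction that amenability places on a $KK^G$-equivalence class.

\begin{cor}\label{cor:range}
Let $G$ be exact. A $G$-algebra $A$ is $KK^G$-equivalent to a $G$-algebra with an amenable action if and only if $A$ belongs to $\CI$.
\end{cor}

\begin{proof}
One direction is Theorem~\ref{thm:BC}. Suppose that $A$ belongs to $\CI$, and let $Y=\Prob(X)$ be as in Example~\ref{eg:Prob}. Then the action on $A\otimes C(Y)$ is amenable. Each compact subgroup fixes a point of $Y$, and $Y$ contracts equivariantly to that point along line segments. Thus $\iota\colon A\to A\otimes C(Y)$ is a weak equivalence. It is invertible by parts \eqref{mn:ideal} and \eqref{mn:weak} of Theorem~\ref{thm:MN}.
\end{proof}

\begin{rem}
Amenability of the action on the state space is not enough for Theorem~\ref{thm:BC}. Let $G$ be an infinite, countable, exact group with property (T). Let $Y=\Prob(X)$ be as above, and equip $A=C(Y)\rtimes G$ with its canonical inner action. Then $G\curvearrowright S(A)$ is amenable by \cite[Remark~2.8]{GGKNV}. For objects of $\CI$, the map from the full to the reduced crossed product is a $KK$-equivalence, since this holds for the generators. Here that map is $A\otimes_{\max}C^*(G)\to A\otimes C^*_r(G)$, and the Kazhdan projection splits off a direct summand $A$ on which it vanishes. On the other hand, Tu's theorem gives $K_*(A)\cong K_*^{\mathrm{top}}(G;C(Y))\cong K_*^{\mathrm{top}}(G;\C)\neq0$. So $A$ does not belong to $\CI$.
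\end{rem}

\subsection{Applications to classifiable C$^*$-algebras}
The separable C$^*$-algebras satisfying the UCT form a localizing subcategory of $KK$. Theorem~\ref{thm:BC} and part~\eqref{mn:UCT} of Theorem~\ref{thm:MN} therefore give:

\begin{cor}\label{cor:UCT}
Let $G$, $A$ and $\alpha$ be as in Theorem~\ref{thm:BC}. If $A\rtimes H$ satisfies the UCT for every compact subgroup $H$ of $G$, then so does $A\rtimes_rG$. In particular, if $G$ is discrete and torsion-free and $A$ satisfies the UCT, then $A\rtimes_rG$ satisfies the UCT.
\end{cor}

Call a C$^*$-algebra \emph{classifiable} if it is unital, simple, separable, nuclear and $\mathcal Z$-stable, and satisfies the UCT. An action is \emph{outer} if $\alpha_g$ is not inner for any $g\neq e$. The next corollary, and only that one, relies on the recent preprint \cite{Gar}.

\begin{cor}
Let $\alpha$ be an amenable, outer action of a countable, torsion-free group $G$ on a classifiable C$^*$-algebra $A$. Then $A\rtimes_rG$ is classifiable.
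\end{cor}

\begin{proof}
The crossed product is simple by \cite[Theorem~3.1]{Kis} and nuclear by \cite[Theorem~4.5]{AD}. By the main result of \cite{Gar}, every amenable action of a countable group on a unital, simple, separable, nuclear, $\mathcal Z$-stable C$^*$-algebra is cocycle conjugate to its tensor product with the trivial action on $\mathcal Z$. Hence $A\rtimes_rG$ is $\mathcal Z$-stable. The UCT follows from Corollary~\ref{cor:UCT}.
\end{proof}

We turn to the classification of the actions themselves, using the following form of the theorem of Gabe and Szab\'o.

\begin{thm}[{\cite[Theorems~3.15 and~6.2]{GS}}]\label{thm:GS}
Let $\alpha$ and $\beta$ be amenable, outer actions of a countable group $G$ on Kirchberg algebras $A$ and $B$. They are cocycle conjugate in each of the following cases:
\begin{enumerate}
\item $A$ and $B$ are stable and $KK^G$-equivalent;
\item $A$ and $B$ are unital, and some invertible element of $KK^G(A,B)$ carries the class of the unital inclusion $\C\to A$ to that of $\C\to B$.
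\end{enumerate}
\end{thm}

\begin{cor}\label{cor:ssa}
Let $G$ be a countable, torsion-free group, and let $\mathcal D$ be a strongly self-absorbing Kirchberg algebra. Let $\alpha$ be an amenable, outer action of $G$ on a unital Kirchberg algebra $A$ with $A\cong A\otimes\mathcal D$. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\delta$ for every action $\delta$ of $G$ on $\mathcal D$. In particular, any two amenable, outer actions of $G$ on $\mathcal D$ are cocycle conjugate.
\end{cor}

\begin{proof}
The action $\alpha\otimes\delta$ is amenable by Theorem~\ref{thm:QAP}. It is also outer. Indeed, if $\alpha_g\otimes\delta_g=\Ad(u)$, then a nonzero slice $v\in A$ of $u$ satisfies $va=\alpha_g(a)v$ for all $a\in A$. As $A$ is simple, $v$ is a multiple of a unitary, and so $g=e$.

By \cite[Theorem~2.2]{DW}, the first factor embedding $\mathcal D\to\mathcal D\otimes\mathcal D$ is asymptotically unitarily equivalent to an isomorphism. Since $A\cong A\otimes\mathcal D$, it follows that the unital, equivariant map $\id_A\otimes1\colon A\to A\otimes\mathcal D$ is a $KK$-equivalence. The only compact subgroup of $G$ is trivial, so this map is a weak equivalence. By Theorem~\ref{thm:BC} and part~\eqref{mn:weak} of Theorem~\ref{thm:MN}, it is a $KK^G$-equivalence, and Theorem~\ref{thm:GS} applies. Finally, if $\alpha$ and $\delta$ are both amenable, outer actions on $\mathcal D$, then both are cocycle conjugate to $\alpha\otimes\delta$.
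\end{proof}

For a countable, torsion-free group $G$, the action on $\mathcal EG$ is free and $\mathcal EG\to BG=\mathcal EG/G$ is a covering. An action $\alpha$ on $A$ then defines a locally trivial bundle $\mathcal EG\times_GA$ over $BG$. An isomorphism from it to the bundle of an action $\beta$ on $B$ is a point-norm continuous family of isomorphisms $\varphi_x\colon A\to B$, for $x\in\mathcal EG$, such that
\begin{equation}\label{eq:bundle}
\varphi_{gx}\circ\alpha_g=\beta_g\circ\varphi_x
\end{equation}
for all $g\in G$ and all $x\in\mathcal EG$.

\begin{cor}\label{cor:Izumi}
Let $G$ be a countable, torsion-free group which embeds coarsely into Hilbert space. Let $\alpha$ and $\beta$ be amenable, outer actions of $G$ on stable Kirchberg algebras $A$ and $B$. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if the bundles $\mathcal EG\times_GA$ and $\mathcal EG\times_GB$ are isomorphic.
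\end{cor}

\begin{proof}
A family as in \eqref{eq:bundle} is an equivariant, $C_0(\mathcal EG)$-linear isomorphism from $C_0(\mathcal EG)\otimes A$ to $C_0(\mathcal EG)\otimes B$. It therefore defines an invertible element of $RKK^G(\mathcal EG;A,B)$. Both $A$ and $B$ belong to $\CI$ by Theorem~\ref{thm:BC}. By part~\eqref{mn:RKK} of Theorem~\ref{thm:MN}, inflation is a fully faithful functor on $\CI$, so $A$ and $B$ are $KK^G$-equivalent. Now apply Theorem~\ref{thm:GS}.

The converse is standard, and does not use amenability. Let $\varphi\colon A\to B$ be an isomorphism, and let $(u_g)_{g\in G}$ be a $\beta$-cocycle with $\varphi\circ\alpha_g=\Ad(u_g)\circ\beta_g\circ\varphi$. The unitary group $U$ of $M(B)$ is contractible in the strict topology, because $B$ is stable. Let $G$ act on $U$ by $g\cdot v=\beta_g(v)u_g^*$. The bundle $\mathcal EG\times_GU$ has a contractible fiber and a paracompact base, so it has a section by \cite{Dold}. This is a strictly continuous map $x\mapsto v_x$ with $v_{gx}=\beta_g(v_x)u_g^*$. Then $\varphi_x=\Ad(v_x)\circ\varphi$ satisfies \eqref{eq:bundle}.
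\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} {\sc C.~Anantharaman-Delaroche}, {\em Syst\`emes dynamiques non commutatifs et moyennabilit\'e}, Math. Ann. 279 (1987), 297--315.

\bibitem{BCL} {\sc J.~Brodzki, C.~Cave, and K.~Li}, {\em Exactness of locally compact groups}, Adv. Math. 312 (2017), 209--233.

\bibitem{BEW} {\sc A.~Buss, S.~Echterhoff, and R.~Willett}, {\em Amenability and weak containment for actions of locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. 301 (2024).

\bibitem{CEO} {\sc J.~Chabert, S.~Echterhoff, and H.~Oyono-Oyono}, {\em Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. 14 (2004), 491--528.

\bibitem{DW} {\sc M.~Dadarlat and W.~Winter}, {\em On the $KK$-theory of strongly self-absorbing $C^*$-algebras}, Math. Scand. 104 (2009), 95--107.

\bibitem{DL} {\sc S.~Deprez and K.~Li}, {\em Property A and uniform embedding for locally compact groups}, J. Noncommut. Geom. 9 (2015), 797--819.

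\bibitem{Dold} {\sc A.~Dold}, {\em Partitions of unity in the theory of fibrations}, Ann. of Math. 78 (1963), 223--255.

\bibitem{GS} {\sc J.~Gabe and G.~Szab\'o}, {\em The dynamical Kirchberg--Phillips theorem}, Acta Math. 232 (2024), 1--77.

\bibitem{Gar} {\sc E.~Gardella}, {\em Equivariant $\mathcal Z$-stability for amenable actions}, arXiv:2611.00995 (2026).

\bibitem{GGKNV} {\sc E.~Gardella, S.~Geffen, J.~Kranz, P.~Naryshkin, and A.~Vaccaro}, {\em Tracially amenable actions and purely infinite crossed products}, Math. Ann. 390 (2024).

\bibitem{Hig} {\sc N.~Higson}, {\em Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. 10 (2000), 563--581.

\bibitem{HK} {\sc N.~Higson and G.~Kasparov}, {\em $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

\bibitem{Izu} {\sc M.~Izumi}, {\em Group actions on operator algebras}, Proceedings of the International Congress of Mathematicians, Vol.~III (2010), 1528--1548.

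\bibitem{Kas} {\sc G.~Kasparov}, {\em Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{Kis} {\sc A.~Kishimoto}, {\em Outer automorphisms and reduced crossed products of simple $C^*$-algebras}, Comm. Math. Phys. 81 (1981), 429--435.

\bibitem{Mey} {\sc R.~Meyer}, {\em On the classification of group actions on $C^*$-algebras up to equivariant $KK$-equivalence}, Ann. K-Theory 6 (2021), 157--238.

\bibitem{MN} {\sc R.~Meyer and R.~Nest}, {\em The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{OAI} {\sc OpenAI}, {\em Equivariant Jiang--Su stability for amenable actions in the unital stably finite case}, preprint, \url{https://github.com/openai/math} (2026).

\bibitem{OS} {\sc N.~Ozawa and Y.~Suzuki}, {\em On characterizations of amenable $C^*$-dynamical systems and new examples}, Selecta Math. (N.S.) 27 (2021).

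\bibitem{RW} {\sc G.~A.~Raggio and R.~F.~Werner}, {\em Quantum statistical mechanics of general mean field systems}, Helv. Phys. Acta 62 (1989), 980--1003.

\bibitem{STY} {\sc G.~Skandalis, J.-L.~Tu, and G.~Yu}, {\em The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002), 807--834.

\bibitem{Suz19} {\sc Y.~Suzuki}, {\em Simple equivariant $C^*$-algebras whose full and reduced crossed products coincide}, J. Noncommut. Geom. 13 (2019), 1577--1585.

\bibitem{Suz26} {\sc Y.~Suzuki}, {\em Free groups amenably act on unital simple AF-algebras}, arXiv:2610.01460 (2026).

\bibitem{Tu} {\sc J.-L.~Tu}, {\em La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

\end{thebibliography}
\end{document}
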